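\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\def\<{\langle}
\def\>{\rangle}
\def\d{{\rm d}}
\def\E{\mathbb{E}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cQ{\mathcal{Q}}
\def\cR{\mathcal{R}}
\def\cT{\mathcal{T}}
\def\fh{\mathfrak{h}}
\def\one{\mathbf{1}}
\def\Av{\operatorname{Av}}
\def\Re{\operatorname{Re}}
\def\eps{\varepsilon}

\begin{document}

\title{Inviscid Leray-$\alpha$ model with vanishing transport noise:\\ eddy viscosity and spontaneous stochasticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\vspace{-30pt}

\begin{abstract}
We study the inviscid Leray-$\alpha$ model on the two- and three-dimensional torus, started from white noise and perturbed by small-scale transport noise, when the regularizing exponent lies slightly above its critical value. We prove that the eddy viscosity survives the removal of the noise. Uniformly in the noise intensity, every Fourier mode relaxes at an explicit rate, which at zero intensity is of order $|k|^{2-\beta}$ with $\beta>0$. As the intensity tends to zero, the solutions converge to a single Markov process. This process solves the deterministic inviscid equation, yet it is mixing, and it is random for almost every initial datum.
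\end{abstract}

\textbf{Keywords:} Leray-$\alpha$ model, transport noise, zero-noise limit, eddy viscosity, spontaneous stochasticity

\textbf{MSC (2020):} 60H15, 60H50, 76F30

\section{Introduction}

This paper concerns the following equation on $\T^d=\R^d/\Z^d$, $d=2,3$:
\begin{equation}\label{spde}
\d u+\Pi(v\cdot\nabla u)\,\d t=\Pi(\circ\,\d W\cdot\nabla u),\qquad v=Ku:=(1+(-\Delta)^{\gamma_0})^{-1}u .
\end{equation}
The velocity $u$ is divergence free, $\Pi$ is the Leray projection, the length $\alpha$ has been set to $1$, and $W$ is a divergence free Gaussian field, white in time. For $\gamma_0>\frac{d-2}4$ and data of finite energy, Luo and Tang \cite{LT} proved that solutions approach those of the viscous model when the noise is concentrated on small scales. Their viscosity is a fixed multiple of the noise intensity, so it disappears when the noise is switched off. Boussinesq's hypothesis, which motivates such limit theorems, asks for more: the eddy viscosity should be produced by the small scales of the fluid itself. We prove that this happens when the fluid is in thermal equilibrium and
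$$\beta:=2\gamma_0-\frac{d-2}{2}>0$$
is small. Vanishing noise then selects one evolution for the \emph{deterministic} inviscid equation. This evolution is random, and its viscosity at wave number $k$ is of order $|k|^{-\beta}$. We first describe the earlier work.

The Leray-$\alpha$ model was proposed as a turbulence model in \cite{CHOT}. Like the Euler equations, it conserves energy and phase-space volume, so white noise is formally invariant. Simulations of truncated Euler flows show that thermalized modes act as a viscosity on the others \cite{CBDB}. Forster, Nelson and Stephen \cite{FNS} predicted by a renormalization group computation that this viscosity depends on the scale. It should do so logarithmically in the critical case and as a power just below it, where the bare viscosity is forgotten. A related prediction, going back to Lorenz \cite{Lor}, is that an inviscid fluid remains random when the noise is removed; see \cite{BMEG}. Such \emph{spontaneous stochasticity} has been proved for particles in rough Gaussian fields \cite{LR} and for discrete multi-scale models \cite{MR}.

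Scaling limits that turn transport noise into viscosity were developed in \cite{FL20,Gal,FGL}. They have been used to control blow-up in the 3D Navier--Stokes equations \cite{FL21,Ag}. Rough transport noise restores uniqueness for a Leray-$\alpha$ model \cite{BBF} and for 2D fluids \cite{CM}; see also \cite{LT26}. In all these results the effect is supplied by a noise of positive intensity.

For equations that preserve white noise, the viscosity created by the nonlinearity can be studied through the resolvent on Wiener chaos \cite{LQSY,GP}. Gaussian limits with a renormalized coefficient are known in supercritical dimensions and at weak coupling in the critical one \cite{CET,CGT}; for fluids see \cite{JP,KRYZ}. Two lines of work are closest to ours. Cannizzaro, Moulard and Toninelli \cite{CMT} proved logarithmic superdiffusion, with a Gaussian scaling limit, for the critical Burgers equation at fixed coupling; see also \cite{CKM}. Armstrong, Bou-Rabee and Kuusi \cite{ABK} obtained a power law with small exponent for the linear problem of diffusion in a given self-similar random flow. We know of no earlier proof of the power law, or of the existence of a random zero-noise limit in equilibrium, for a nonlinear fluid equation.

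The next two subsections give the precise model and the results.

\subsection{The precise model}

Let $H$ be the space of divergence free fields in $L^2(\T^d,\R^d)$ with zero mean. Let $P_r$ be the projection on frequencies $|k|\le r$, where $k\in2\pi\Z^d\setminus\{0\}$. Let $\xi$ be white noise on $H$, with law $\mu$. Other temperatures reduce to this one by rescaling time. Since $\xi$ is only a distribution, we regularize \eqref{spde} as
\begin{equation}\label{galerkin}
\d u+B_M(u)\,\d t=P_R\Pi(\circ\,\d W^N\cdot\nabla u),\qquad u_0=P_R\xi,\qquad B_M(u)=P_M\Pi(KP_Mu\cdot\nabla P_Mu).
\end{equation}
Here $W^N$ is the noise of \cite{LT}, with frequencies up to $2\pi N$ and intensity proportional to $\kappa>0$ (see Section \ref{sec-noise}), and $R\ge M+2\pi N$. This system conserves energy. Its scaling limit is of the type found in \cite{FL20}.

\begin{proposition}\label{prop-N}
Fix $\kappa$ and $M$. As $N\to\infty$, the process $P_Mu$ converges in law to the stationary solution $u^{\kappa,M}$, with marginal $P_M\xi$, of
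\begin{equation}\label{ou}
\d u+B_M(u)\,\d t=\kappa\Delta u\,\d t+\sqrt{2\kappa}\,(-\Delta)^{1/2}P_M\,\d\mathcal W ,
\end{equation}
where $\mathcal W$ is a cylindrical Wiener process on $H$.
\end{proposition}

Thus $\kappa$ is the viscosity supplied by the noise, and our subject is the limit $\kappa\to0$. Put
$$\sigma(r)=\beta^{-1/2}r^{-\beta}.$$
We call $(\kappa,M)$ \emph{admissible} if $\sigma(M)\le\kappa\le1$. This only asks that the cutoff be large; in particular $M$ may tend to infinity before $\kappa$ tends to zero. With $K(p)=(1+|p|^{2\gamma_0})^{-1}$, define
\begin{equation}\label{def-nu}
\nu(r)^2=\kappa^2+c_d\int_{r<|p|\le M}\frac{K(p)^2}{|p|^2}\,\frac{\d p}{(2\pi)^d},\qquad c_d=\frac{d^2-2}{d(d+2)} .
\end{equation}
Let $\nu_*$ be the same function with $\kappa=0$ and $M=\infty$. It is comparable to $\sigma$.

\subsection{Main results}

We write $\fh_k$ for the space of complex divergence free plane waves of frequency $k$, and $\<u,e\>=\int u\cdot e\,\d x$. The first result identifies the viscosity at every scale, uniformly in the noise.

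\begin{theorem}[Eddy viscosity]\label{thm-visc}
There are $\beta_0>0$ and $C$, depending only on $d$, such that the following holds for $0<\beta\le\beta_0$. For every admissible $(\kappa,M)$, every $|k|\le M$ and every unit vector $e\in\fh_k$, the process $u=u^{\kappa,M}$ satisfies
\begin{equation}\label{relax}
\sup_{t\ge0}\Big\|\E\big[\<u_t,e\>\,\big|\,u_0\big]-{\rm e}^{-\nu(|k|)|k|^2t}\<u_0,e\>\Big\|_{L^2}\le C\beta^{1/8}.
\end{equation}
\end{theorem}

The error does not grow with $k$ or with $1/\kappa$, although the number of scales between $k$ and the dissipation scale is unbounded. The dynamical exponent at zero noise is therefore exactly $2-\beta$, as the computation of \cite{FNS} predicts for this model. The second result constructs the zero-noise limit.

\begin{theorem}[Zero-noise limit]\label{thm-zero}
After decreasing $\beta_0$, for $0<\beta\le\beta_0$ there is a stationary Markov process $u^*$, with marginal $\mu$ and continuous paths in $H^{-4}$, with the following properties.
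\begin{itemize}
\item[\rm(i)] As $\kappa\to0$ along any admissible pairs, $u^{\kappa,M}\to u^*$ in law in $C([0,T];H^{-4})$ for every $T$.
\item[\rm(ii)] $u^*$ solves the deterministic inviscid Leray-$\alpha$ equation: for every trigonometric polynomial $\phi\in H$ and every $t$,
$$\<u^*_t-u^*_0,\phi\>=\lim_{\rho\to\infty}\int_0^t\<P_\rho u^*_\tau,KP_\rho u^*_\tau\cdot\nabla\phi\>\,\d\tau\quad\text{in }L^2 .$$
\item[\rm(iii)] $u^*$ satisfies \eqref{relax} for all $k$, with $\nu_*$ in place of $\nu$. Its semigroup satisfies $S_tf\to\int f\,\d\mu$ in $L^2(\mu)$ as $t\to\infty$, for every $f\in L^2(\mu)$.
\item[\rm(iv)] For $\mu$-almost every initial datum, the conditional law of $u^*$ is not a Dirac mass.
\end{itemize}
\end{theorem}

By Proposition \ref{prop-N}, $u^*$ is also a limit of the conservative systems \eqref{galerkin} with $\kappa\to0$, provided $N\to\infty$ fast enough. By (iii), the conditional variance of $\<u^*_t,e\>$ given $u_0^*$ has mean $1-{\rm e}^{-2\nu_*(|k|)|k|^2t}+O(\beta^{1/8})$. So nearly all the variance of the mode $k$ is created afresh in a time of order $|k|^{\beta-2}$, with no noise in the equation. Approximating densities by cylinder functions extends the convergence to all initial laws that are absolutely continuous with respect to $\mu$, such as that of $\bar u+\xi$ with $\bar u\in H$. We do not treat data of finite energy, or exponents $\gamma_0$ far from $\frac{d-2}4$, such as the classical value $1$.

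We take the chaos calculus and the commutator with the number operator from \cite{LQSY,GP}. Splitting the nonlinearity by separation of scales, with a scale-dependent viscosity, comes from \cite{CET,CGT,CMT}. Explicit approximate correctors of that kind make a small error each time the viscosity doubles, and for a power law these errors add up without bound. We use instead the \emph{exact} correctors of the high modes and argue by induction from small to large scales, in the spirit of \cite{AV,ABK}. Three observations close the induction. A cutoff in the sum of the moduli of the frequencies has a commutator that is bounded uniformly in the order of the chaos. The one error term that is not small becomes small after averaging over the scale that separates high from low modes. Finally, the recursion for the viscosity is stable because it mixes directions.

Section \ref{sec-setting} fixes the notation. Section \ref{sec-prep} contains the basic estimates and introduces the correctors. Theorems \ref{thm-visc} and \ref{thm-zero} are proved in Sections \ref{sec-visc} and \ref{sec-zero}. Appendix \ref{app-A} proves Proposition \ref{prop-N}, and Appendix \ref{app-B} treats the recursion for the viscosity.

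\section{Functional setting and choice of noise}\label{sec-setting}

The letters $k,l,m,q$ denote nonzero points of $2\pi\Z^d$, and $\Pi_k$ is the projection on $k^\perp$. We identify a wave in $\fh_k$ with its amplitude. Constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$ unless stated otherwise. Throughout, $\beta$ is small and $(\kappa,M)$ is admissible. Since $K(l)^2\asymp\beta\sigma(|l|)^2|l|^{2-d}$, we have for $1\le r\le r'$
\begin{gather}
\nu(r)\asymp\kappa+\sigma(r),\qquad 0\le\nu(r)^2-\nu(r')^2\lesssim\beta\log(r'/r)\,\sigma(r)^2,\label{nu}\\
\sum_{|l|\le r'}\frac{K(l)^2}{|l|(|l|+r)}\lesssim\beta\big(1+\log(r'/r)\big)\sigma(r)^2,\qquad
\sum_{l}\frac{K(l)^2(1+|l|/r)^{7\beta/4}}{|l|(|l|+r)}\lesssim\sigma(r)^2 .\label{sums}
\end{gather}

\subsection{Choice of noise}\label{sec-noise}

Fix $\gamma\in(0,d/2)$. Let $\theta^N_n$ be proportional to $|n|^{-\gamma}\one_{1\le|n|\le N}$, with unit norm in $\ell^2(\Z^d)$. Let $(g_j)$ be an orthonormal basis of $H$ made of sines and cosines, with frequencies $2\pi n_j$. With independent Brownian motions $W^j$, set
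$$W^N=\sqrt{2c\kappa}\sum_j\theta^N_{n_j}g_jW^j,\qquad c=8\ \ (d=2),\qquad c=5/2\ \ (d=3).$$
By \cite[Section 3.2]{LT}, the It\^o--Stratonovich corrector of this noise converges to $\kappa\Delta$ on every trigonometric polynomial in $H$.

\subsection{The generator}

The chaos decomposition identifies $L^2(\mu)$ with the symmetric Fock space over $\bigoplus_k\fh_k$; the vector $e\in\fh_k$ corresponds to the function $\<\cdot,e\>$. The inner product $(\cdot,\cdot)$ is antilinear in its first argument. A vector is a function of \emph{configurations} $(k_1,\dots,k_n)$, whose entries we call particles and whose \emph{momentum} is $\sum k_i$. Annihilation operators are written $a_k$, or $a_e$ when the polarization matters. We use the multipliers
$$\cN=n,\qquad\cP=\sum|k_i|,\qquad\cD=\sum|k_i|^2,$$
and the norms
$$\|\psi\|_1=\|\cD^{1/2}\psi\|,\qquad\|\psi\|_{\rho,\theta}=\big\|(1\vee\cP/\rho)^{-\theta\beta}\cD^{1/2}\psi\big\| .$$
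For matrices $E_q$ on $\fh_q$ put $\cD[E]=\sum_q|q|^2a_q^*E_qa_q$. Vectors called $\psi,f,F$ have mean zero.

The field $B_M$ is tangent to spheres. It is also divergence free on $P_MH$: the part $Ku\cdot\nabla(\cdot)$ of its derivative is skew-symmetric, and the trace of the other part is the integral of a gradient. Hence $-B_M$ defines a skew-symmetric derivation on polynomials. It sends $e\in\fh_k$ to the element of the second chaos with kernel
\begin{equation}\label{vertex}
b(l,m)e=\tfrac{\rm i}2\big(K(l)\,\Pi_lk\otimes\Pi_me+K(m)\,\Pi_le\otimes\Pi_mk\big),\qquad l+m=k .
\end{equation}
A derivation with quadratic coefficients changes $\cN$ by $1$, $-1$ or $-3$, and skew-symmetry excludes $-3$. So the generator of \eqref{ou} is the compression to the modes $|k|\le M$ of
$$-\kappa\cD+A,\qquad A=A_+-A_+^*,\qquad A_+=\sum_{l+m=k}b(l,m)\,a_l^*a_m^*a_k .$$
We say that $A_+$ \emph{splits} $k$ into $l$ and $m$. In estimates we label these so that $|l|\le|m|$. Then
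\begin{equation}\label{triad}
|b(l,m)|\lesssim|k|K(l),\qquad|m|\gtrsim|k|+|l|,\qquad0\le|l|+|m|-|k|\le2|l| .
\end{equation}

Let $\Gamma_r$ be the Fock space over the modes $r<|k|\le M$, and $L_r$ the compression of $-\kappa\cD+A$ to $\Gamma_r$. Write $L=L_0$. These operators preserve momentum, and $L_r^*=(-1)^\cN L_r(-1)^\cN$. Estimates for $L_r^*$ therefore hold for $L_r$ as well.

\begin{lemma}\label{lem-reg}
If $\Re\lambda\ge0$ and $f\in\Gamma_r$ is a polynomial, then $(\lambda-L_r)\psi=f$ has a unique solution with $\|\cN^p\psi\|<\infty$ for all $p$. For $r=0$ and $\Re\lambda>0$, it is given by the resolvent of the Markov semigroup $S_t^{\kappa,M}$ of \eqref{ou}.
\end{lemma}

\begin{proof}
There are finitely many modes, so $A_+$ is bounded by $C_M\cN^{3/2}$. Compress the equation to at most $n$ particles and test with $\cN^{2p}\psi$. The commutator gains a factor $1/\cN$, so
$$\kappa\|\cN^{p+1/2}\psi\|^2\le\|\cN^pf\|\,\|\cN^p\psi\|+C_{p,M}\|\cN^{p+1/4}\psi\|^2 .$$
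The last term is absent for $p=0$. Interpolation gives bounds uniform in $n$, and we let $n\to\infty$. The case $p=0$ gives uniqueness. Finally, $\psi$ is a limit of polynomials in the graph norm, so it lies in the domain of the Markov generator.
\end{proof}

\section{Some preparations}\label{sec-prep}

Put $\Lambda=\lceil\beta^{-1/2}\rceil$. For $\rho\ge1$, let $\Av_\rho$ denote the average over $r$ in
$$I(\rho)=\{2^i\rho:\ \Lambda<i\le2\Lambda\}.$$
For such $r$ we have $(r/\rho)^\beta\lesssim1$ and $\beta\log(r/\rho)\lesssim\beta^{1/2}$. A small number $s\in(0,1/4]$, depending only on $d$, will be fixed in Section \ref{sec-visc}. We assume $\beta\le s/2$, and $s'$ stands for either $0$ or $s$. Let $\varphi$ equal $1$ on $[0,1]$, vanish on $[2,\infty)$ and be linear in between.

\subsection{Estimates on the nonlinearity}

The pairing $(\psi',A_+\psi)$ is a sum over splittings $Y\to Y'$ of configurations. Primes on $\cN,\cP,\cD$ mean evaluation at $Y'$. All our bounds come from the following Schur test.

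\begin{lemma}\label{lem-schur}
Multiply the term of each splitting in $(\psi',A_+\psi)$ by a number $c$. Let $\omega>0$ be a function of the splitting, and suppose that, summing over splittings with $c\ne0$,
$$\sum_{(l,m)\text{ in }Y'}\omega\le U(Y')^2,\qquad\sum_{k\text{ in }Y}\ \sum_{l+m=k}\frac{|c|^2|k|^2K(l)^2}{\omega}\le V(Y)^2 .$$
Then the sum of the absolute values of the terms is $\lesssim\|U\psi'\|\,\|V\psi\|$.
\end{lemma}

\begin{proof}
Let $X$ be the configuration of the particles that do not take part. Each term is at most $C|c||k|K(l)\,|a_la_m\psi'(X)|\,|a_k\psi(X)|$. Apply the Cauchy--Schwarz inequality with weight $\omega$. Then use $\sum_{X,k}h(k,X)|a_k\psi(X)|^2=\sum_Y|\psi(Y)|^2\sum_{k\text{ in }Y}h(k,Y\setminus k)$ and its analogue for pairs.
\end{proof}

In particular, a weight that changes by a bounded factor under the splittings can be moved from one vector to the other. Let $A^\flat_{r,+}$ keep the splittings with $|l|\le r$, and put $A_r^\flat=A^\flat_{r,+}-(A^\flat_{r,+})^*$.

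\begin{lemma}\label{lem-comm}
{\rm(a)} If $|c|\le1/\cN$, the sum in Lemma \ref{lem-schur} is $\lesssim\|\sigma(\cP)^{1/2}\psi'\|_1\|\sigma(\cP)^{1/2}\psi\|_1$.

{\rm(b)} If $r\in I(\rho)$ and $F=\varphi(\cP/\rho)\cN^{2s'}\psi$, then
$$|\Re(\psi,A_r^\flat F)|\lesssim\beta^{1/4}\sigma(\rho)\|\cN^{s'}\psi\|_{\rho,7/8}^2+s'\|\one_{\cP\le2\rho}\,\sigma(\cP)^{1/2}\cN^{s'}\psi\|_1^2 .$$

{\rm(c)} If $F$ has at most two particles and is supported in $\{\rho\le\cP\le r\}$, then
$$|(\psi,A^\flat_{r,+}F)|\lesssim\big(\beta+\beta\log(r/\rho)\big)^{1/2}\sigma(\rho)\,\|\one_{\rho\le\cP\le3r}\psi\|_1\|F\|_1 .$$
\end{lemma}

\begin{proof}
(a) Take $\omega=\sigma(\cP')(|m|^2+\cD'/\cN')/\cN'$, so that $U^2\lesssim\sigma(\cP')\cD'$. With $t=\cP/\cN$ we have $\cD'/\cN'\gtrsim t^2$ and $\sigma(\cP)/\sigma(\cP')\lesssim(1+|l|/t)^\beta$. By \eqref{sums},
$$V^2\lesssim\frac{\cD\,\sigma(t)^2}{\cN\sigma(\cP)}=\cD\,\sigma(\cP)\,\cN^{2\beta-1}\le\cD\,\sigma(\cP).$$

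(b) By skew-symmetry we must estimate the sum over $|l|\le r$ with
$$c=\cN^{2s'}\big(\varphi(\cP/\rho)-\varphi(\cP'/\rho)\big)+\varphi(\cP'/\rho)\big(\cN^{2s'}-\cN'^{2s'}\big).$$
The second part is $O(s'\cN^{2s'-1})$ and vanishes unless $\cP\le\cP'\le2\rho$, so (a) applies. The first part is $O(\cN^{2s'}\min(1,|l|/\rho))$ by \eqref{triad}. It vanishes unless $\cP\le2\rho$, and then $\cP'\lesssim\rho+|l|\lesssim r$. Move the powers of $\cN$ to the two vectors and take $\omega=|m|^2|l|/\cP'$. Then $U^2\le\cD'$ and
$$V^2\lesssim\cD\sum_{|l|\le r}K(l)^2\min\Big(1,\frac{|l|}\rho\Big)^2\,\frac{\rho+|l|}{|l|^3}\lesssim\cD\,\beta^{1/2}\sigma(\rho)^2 .$$

(c) Take $\omega=\cD'\gtrsim\rho^2+|l|^2$ and use \eqref{sums}.
\end{proof}

\subsection{The correctors of the high modes}

Let $r\ge1$, $|q|\le2^{-\Lambda}r$ and $e\in\fh_q$. Let $J_e^r\in\Gamma_r$ be the part of $A_+e$ with $r<|l|,|m|\le M$. Define the corrector $\chi_e^r\in\Gamma_r$ and the viscosity matrix $\Theta^r_q$ on $\fh_q$ by
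\begin{equation}\label{def-chi}
-L_r\chi_e^r=J_e^r,\qquad(e,\Theta_q^re')=\kappa(e,e')+|q|^{-2}(J_e^r,\chi_{e'}^r).
\end{equation}
The matrix is Hermitian because $(-1)^\cN J_e^r=J_e^r$. The corrector has momentum $q$, so it has at least two particles. If $r\ge M$, then $\chi^r_e=0$ and $\Theta_q^r=\kappa$.

Given $r$, call a particle \emph{high} if its modulus exceeds $r$. Subscripts $>$ and $<$ on $\cN,\cP,\cD$ refer to the high and the remaining particles. For $F$ supported in $\{\cP\le2\rho\}$ and $r\in I(\rho)$, put
$$C_rF=\sum_e\chi_e^r\otimes a_eF,\qquad\bar C_\rho=\Av_\rho C_r,$$
where $e$ runs over an orthonormal basis of plane waves. Let $A^>$ be the part of $A$ in which $k,l,m$ are all high, and define
\begin{gather*}
\cE_r(\psi,x)=\big(\psi,\one_{\cN_>\ge1}(A-A^>)x\big),\qquad
\cQ_\rho(\psi,F)=\Av_\rho\big(\psi,(\cD[\Theta^r]-A_r^\flat)F\big),\\
\cR_\rho(\psi,F)=\Av_\rho\big[(\psi,(\lambda+\kappa\cD_<)C_rF)-\cE_r(\psi,C_rF)\big].
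\end{gather*}
These forms make sense for $\psi$ in the full Fock space.

\begin{lemma}\label{lem-id}
Let $r_0\le\rho$, and let $\psi$ solve $(\bar\lambda-L_{r_0}^*)\psi=f$ as in Lemma \ref{lem-reg}. If $F\in\Gamma_{r_0}$ is supported in $\{\cP\le2\rho\}$, then
\begin{equation}\label{identity}
(f,F+\bar C_\rho F)=\lambda(\psi,F)+\cQ_\rho(\psi,F)+\cR_\rho(\psi,F).
\end{equation}
\end{lemma}

\begin{proof}
We compute $(\psi,(\lambda+\kappa\cD-A)(F+C_rF))$; the pairing with $\psi$ performs the compression. The part of $AF$ not contained in $A_r^\flat F$ is $\sum_eJ_e^r\otimes a_eF$. By \eqref{def-chi} it cancels $(\kappa\cD_>-A^>)C_rF$. The part of $(A-A^>)C_rF$ without high particles is $-\sum_{e,e'}(J^r_{e},\chi^r_{e'})a_e^*a_{e'}F$. By conservation of momentum, this equals $(\kappa\cD-\cD[\Theta^r])F$. The remaining terms form $\cR_\rho$.
\end{proof}

The next lemma is the main estimate. We state it for general families, because it will also be applied to differences of correctors.

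\begin{lemma}\label{lem-error}
For $r\in I(\rho)$ and $e\in\fh_q$, $|q|\le2\rho$, let $y_e^r$ be linear in $e$, have momentum $q$ and consist of high particles. Assume $\|\cN^sy_e^r\|_{r,3/4}\le b|q||e|$. Let $F$ be supported in $\{\cP\le2\rho\}$, and put $x_r=\sum_ey_e^r\otimes a_eF$ and $\Xi=b\,\|\cN^{s'}\psi\|_{\rho,7/8}\|\cN^{-s'}F\|_1$. Then
$$\Av_\rho|\cE_r(\psi,x_r)|\lesssim\beta^{1/4}\sigma(\rho)\,\Xi,\qquad|(\psi,x_r)|+\rho^{-2}|(\psi,\cD_<x_r)|\lesssim r^{-2}\,\Xi,\qquad\|x_r\|\lesssim br^{-1}\|F\|_1 .$$
\end{lemma}

\begin{proof}
Fix $r$. The vector $x=x_r$ is supported on configurations with $\cN_>\ge2$ and $\cP_<\le2\rho$. The $y_e^r$ with different momenta have disjoint supports, so
\begin{equation}\label{x-bound}
\big\|(\cP_>/r)^{-3\beta/4}\cN_>^s\cD_>^{1/2}(\cN_<+1)^{-s'}x\big\|\lesssim b\|\cN^{-s'}F\|_1 .
\end{equation}
In every term under consideration, $\cN_<+1$ on the side of $x$ is at most a constant times $\cN$ on the side of $\psi$. We may therefore take $s'=0$. When $\cN_>\ge1$, the inequalities $\cD_>\ge r^2\cN_>$ and $\cP_>^2\le\cN_>\cD_>$ give
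\begin{equation}\label{key}
r\,\cN_>^{1/2}(\cP_>/r)^{s/2}\le\cN_>^s(\cP_>/r)^{-s/2}\cD_>^{1/2}.
\end{equation}
Since $\beta\le s/2$, we obtain
\begin{equation}\label{two}
\|r\,\cN_>^{1/2}(\cP_>/r)^{s/2}x\|\lesssim b\|F\|_1,\qquad\|\one_{\cN_>\ge1}(\cP/r)^{-s/2}\psi\|_1\lesssim\|\psi\|_{\rho,7/8}.
\end{equation}
This proves the last two assertions. The terms of $\cE_r$ fall into three classes.

\emph{Class 1: splittings with $|l|\le r$, and their adjoints.} Both $Y$ and $Y'$ have a high particle and satisfy $\cP_<\le3r$. Each of $\cN_>,\cP,\cD$ is comparable on $Y$ and $Y'$. In $Y$, the particles of modulus at most $r/2$ have total modulus at most $2\rho$, and there are $O(\cN_>)$ others. Take $\omega=|l||m|(1+|m|/r)$. Then $U^2\lesssim r(r+\cD'/r)\lesssim\cD'$.

By \eqref{sums} and \eqref{triad}, a particle $k$ with $|k|>r/2$ contributes $O(\beta r^2\sigma(r)^2)$ to $V^2$. A smaller one contributes $O(|k|^2\sigma(|k|)^2)$, and these contributions add up to $O(\rho^2\sigma(\rho)^2)$ because $t\sigma(t)^2$ is increasing. Thus $V^2\lesssim\beta\sigma(\rho)^2r^2\cN_>$. Moving weights and using \eqref{two}, we bound this class by $C\beta^{1/2}\sigma(\rho)\Xi$.

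\emph{Class 2: a particle of $x$ that is not high splits into two high particles.} Take $\omega=|m|^2(\cP'/r)^{-7\beta/4}/\cN'_>$. Then $U^2\le(\cP'/r)^{-7\beta/4}\cD'$. Since $\cP'/r\lesssim(\cP_>/r)(|l|/r)$ and $\cD_<\le4\rho^2$, the second bound in \eqref{sums} gives
$$V^2\lesssim\rho^2\sigma(r)^2\cN_>(\cP_>/r)^s .$$
By \eqref{two}, this class is at most $C2^{-\Lambda}\sigma(\rho)\Xi$.

\emph{Class 3: two high particles of $x$ merge into $k$ with $|k|\le r$, and a high particle remains.} Now $Y'$ is the configuration of $x$ and $Y$ that of $\psi$. Take $\omega=|m|^2(\cP'_>/r)^{-3\beta/2}(\cN'_>)^{2s-1}$, so that $\|Ux\|\lesssim b\|F\|_1$ by \eqref{x-bound}. We have $\cN'_>\asymp\cN_>$ and $\cP'_>/r\lesssim(\cP_>/r)(|l|/r)$. Hence, by \eqref{sums} and \eqref{key},
$$V^2\lesssim\sigma(r)^2\,r^2G_r\,\cN_>^{1-2s}(\cP_>/r)^s\lesssim\sigma(r)^2\,G_r\,(\cP/r)^{-s}\cD .$$
Here $G_r(Y)$ is the sum of $|k|^2/r^2$ over those $k$ in $Y$ with $|k|\le r$ whose removal leaves $\cP_<\le2\rho$. Let $k_*$ be the least modulus above $2\rho$ that occurs in $Y$. Then
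$$G_r\lesssim(\rho/r)^2+(k_*/r)^2\one_{k_*\le r},\qquad\text{so}\qquad\Av_\rho G_r\lesssim1/\Lambda\le\beta^{1/2}.$$
By the Cauchy--Schwarz inequality in $r$, the average of this class is at most $C\beta^{1/4}\sigma(\rho)\Xi$.
\end{proof}

\subsection{The recursion for the viscosity}

Put $\delta=\beta^{1/4}$ and divide the scales into windows with endpoints $z_w={\rm e}^{w\delta/\beta}$, $w\ge0$. Define $w(r)$ by $z_{w(r)}\le r<z_{w(r)+1}$. Note that $w(r)=w$ for all $r\in I(z_w)$. Set
$$\sigma_w=\sigma(z_w),\qquad\nu_w=\nu(z_w),\qquad\mathsf W_w=\tfrac12(\nu_w^2-\nu_{w+1}^2)\lesssim\delta\sigma_w^2 .$$
For $w\ge w(r)+2$, the vector $J_e^w:=\one_{2z_w<\cP\le2z_{w+1}}J_e^r$ does not depend on $r$. For a family of Hermitian matrices $E=(E_q^r)_{|q|\le2^{-\Lambda}r}$, let $\bar E^w=\Av_{z_{w+1}}E^r$ and define the family $\cT E$ by
$$(e,(\cT E)_q^re)=|q|^{-2}\sum_{w\ge w(r)+2}\nu_w^{-2}\big(\cD^{-1}J_e^w,\cD[\bar E^w]\cD^{-1}J_e^w\big).$$
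The following lemma is proved in Appendix \ref{app-B}.

\begin{lemma}\label{lem-stab}
{\rm(a)} For $|e|=1$ we have $(J_e^w,\cD^{-1}J_e^w)=|q|^2(\mathsf W_w+O(\beta\sigma_w^2))$.

{\rm(b)} There is $\varsigma\in(0,1/8]$, depending only on $d$, with the following property for $\varsigma'\in\{0,\varsigma\}$ and $w_0\ge0$. If $E$ is bounded and $\|(E+\cT E)_q^r\|\le\nu(r)^{1-\varsigma'}$ for all $r\ge z_{w_0}$ and all $q$, then $\|E_q^r\|\lesssim\nu(r)^{1-\varsigma'}$ for the same $r,q$.
\end{lemma}

\section{Eddy viscosity}\label{sec-visc}

With constants $C_1,C_2$ to be chosen, say that $r$ is \emph{good} if, for all $|q|\le2^{-\Lambda}r$ and all unit $e\in\fh_q$,
\begin{equation}\label{good}
\|\cN^s\chi_e^r\|_{r,5/8}\le C_1|q|,\qquad\|\Theta_q^r-\nu(r)\|\le C_2\beta^{1/8}\nu(r).
\end{equation}
We choose $s,C_1,C_2,\beta_0$ in this order, and always assume $C_2\beta^{1/8}\le1/2$. Until the end of Proposition \ref{prop-good}, implicit constants do not depend on $C_1,C_2$. If all $r\ge\rho$ are good and $|\lambda|\lesssim\nu(\rho)\rho^2$, Lemma \ref{lem-error} gives
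\begin{equation}\label{R-bound}
|\cR_\rho(\psi,F)|\lesssim C_1\beta^{1/4}\nu(\rho)\|\cN^{s'}\psi\|_{\rho,7/8}\|\cN^{-s'}F\|_1 .
\end{equation}

\subsection{An a priori estimate}

In this subsection all $r\ge\rho_0$ are good, $\Re\lambda\ge0$ and $|\lambda|\lesssim\nu(\rho_0)\rho_0^2$. When $s'=s$, we assume that $\sigma(\cP)\lesssim\sigma(\rho_0)$ on the support of $\psi$. Put
$$\rho_j=2^{j/\beta}\rho_0,\qquad F_j=\varphi(\cP/\rho_j)\cN^{2s'}\psi,\qquad[\psi]_\theta=\|\cN^{s'}\psi\|_{\rho_0,\theta}.$$
Thus $\sigma(\rho_j)=2^{-j}\sigma(\rho_0)$. Summing the weights at each value of $\cP$ shows that
\begin{equation}\label{blocks}
\sum_{j\ge0}2^{-2\theta j}\|\cN^{s'}\psi\|_{\rho_j,7/8}^2\lesssim[\psi]_\theta^2,\qquad5/8\le\theta\le3/4 .
\end{equation}

\begin{lemma}\label{lem-coer}
Let $\theta\in\{5/8,3/4\}$ and $\sigma(\rho_n)\ge\kappa$. For every $\psi$ with $[\psi]_\theta<\infty$,
$$\sum_{j\le n}2^{(1-2\theta)j}\Re(\cQ_{\rho_j}+\cR_{\rho_j})(\psi,F_j)\ge\sigma(\rho_0)\Big(c\,[\one_{\cP\le\rho_n}\psi]_\theta^2-C(s+C_1\beta^{1/4})[\psi]_\theta^2\Big),$$
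where $c,C>0$ depend only on $d$.
\end{lemma}

\begin{proof}
We may assume $C_1\ge1$. Since $\Theta^r_q\ge\nu(r)/2$, the term $\cD[\Theta^r]$ contributes at least $c\sigma(\rho_j)\|\one_{\cP\le\rho_j}\cN^{s'}\psi\|_1^2$ for each $j$. These contributions add up to the positive term. For $j\le n$ we have $\nu(\rho_j)\asymp\sigma(\rho_j)$, so \eqref{blocks} controls both \eqref{R-bound} and the first term in Lemma \ref{lem-comm}(b). For the second term in that lemma, use
$$\sum_j2^{(1-2\theta)j}\one_{\cP\le2\rho_j}\,\sigma(\cP)\lesssim\sigma(\rho_0)(1\vee\cP/\rho_0)^{-2\theta\beta},$$
which holds on the support of $\psi$ when $s'=s$.
\end{proof}

\begin{proposition}\label{prop-apriori}
Let $s$ and $C_1\beta^{1/4}$ be small. If $r_0\le\rho_0$ and $(\bar\lambda-L_{r_0}^*)\psi=f$, then
$$\nu(\rho_0)[\psi]_{5/8}^2\lesssim|(f,\cN^{2s'}\psi)|+\sup_j|(f,F_j+\bar C_{\rho_j}F_j)| .$$
\end{proposition}

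\begin{proof}
Test the equation with $\cN^{2s'}\psi$. By Lemma \ref{lem-comm}(a),
\begin{equation}\label{bare}
\kappa\|\cN^{s'}\psi\|_1^2\le|(f,\cN^{2s'}\psi)|+Cs'\|\sigma(\cP)^{1/2}\cN^{s'}\psi\|_1^2 .
\end{equation}
If $\kappa>\sigma(\rho_0)$, the last term can be absorbed and we are done. Otherwise let $n$ be the largest index with $\sigma(\rho_n)\ge\kappa$. Insert $\sigma(\cP)\le\kappa+\kappa^{-1/4}\sigma(\cP)^{5/4}$ in \eqref{bare}. This gives
$$\sigma(\rho_0)[\one_{\cP>\rho_n}\psi]_{5/8}^2\lesssim\Big(\frac\kappa{\sigma(\rho_0)}\Big)^{1/4}\kappa\|\cN^{s'}\psi\|_1^2\lesssim|(f,\cN^{2s'}\psi)|+s\,\sigma(\rho_0)[\psi]_{5/8}^2 .$$
Combine this with Lemma \ref{lem-coer} and \eqref{identity}, noting that $\Re\lambda(\psi,F_j)\ge0$, and absorb the small terms.
\end{proof}

We now fix $s$ small enough for this absorption and for the identical one in Lemma \ref{lem-compare}.

\subsection{Induction on the scale}

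\begin{proposition}\label{prop-good}
For suitable $C_1,C_2,\beta_0$, every $r\ge1$ is good.
\end{proposition}

\begin{proof}
All $r\ge M$ are good. Suppose that all $r\ge z_{w_0+1}$ are good, and let $w(r_0)=w_0$. Fix $q$ and a unit $e\in\fh_q$. Write $J=J_e^{r_0}$, $\chi=\chi_e^{r_0}$ and $\psi=(-1)^\cN\chi$, so that $-L_{r_0}^*\psi=J$. By \eqref{sums},
\begin{equation}\label{J-bound}
\|(1\vee\cP/\rho)^{5\beta/8}\cD^{-1/2}\one_{\cP\ge\rho}J\|\lesssim|q|\sigma(\rho),\qquad\rho\ge r_0 .
\end{equation}

\textbf{Step 1: the corrector.} Apply Proposition \ref{prop-apriori} with $\lambda=0$, $s'=s$ and $\rho_0=z_{w_0+1}$. The norms at $r_0$ and at $\rho_0$ are equivalent. The vector $\bar C_{\rho_j}F_j$ has at least three particles, so it is orthogonal to $J$. By \eqref{J-bound},
$$\nu(\rho_0)[\psi]_{5/8}^2\lesssim|q|\sigma(r_0)[\psi]_{5/8}.$$
Hence $\|\cN^s\chi\|_{r_0,5/8}\le C|q|$, where $C$ does not depend on $C_1,C_2$. We take $C_1=C\vee1$.

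\textbf{Step 2: a formula for the viscosity.} For $w\ge w_0+2$ put
$$\cD_w=\cD[\bar\Theta^w],\qquad F^w=\cD_w^{-1}J_e^w .$$
Then $\nu_w\|F^w\|_1\lesssim\sqrt\delta\,\sigma_w|q|$. Apply \eqref{identity} with $\rho=z_{w+1}$ and $F=F^w$. Since $\psi$ has no one-particle component and agrees with $\chi$ on two particles, we get
\begin{equation}\label{window}
(\chi,J_e^w)=(J_e^w,\cD_w^{-1}J_e^w)+X_w,\qquad X_w=\Av_{z_{w+1}}(\psi,A^\flat_{r,+}F^w)-\cR_{z_{w+1}}(\psi,F^w).
\end{equation}
By Lemma \ref{lem-comm}(c) and \eqref{R-bound},
$$|X_w|\lesssim|q|\sigma_w\Big(\delta\|\one_{z_w\le\cP\le3z_{w+2}}\psi\|_1+\beta^{1/4}\sqrt\delta\,(\sigma(r_0)/\sigma_w)^{3/4}\|\psi\|_{r_0,3/4}\Big).$$
The sets in the first term have bounded overlap, and $\sigma_{w+1}={\rm e}^{-\delta}\sigma_w$. Using the Cauchy--Schwarz inequality for the first term and summing the second, we find
\begin{equation}\label{X-sum}
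\sum_{w\ge w_0+2}\Big(\frac{\sigma(r_0)}{\sigma_w}\Big)^{1/8}|X_w|\lesssim\big(\sqrt\delta+\beta^{1/4}\delta^{-1/2}\big)\sigma(r_0)|q|\,\|\psi\|_{r_0,3/4}\lesssim\beta^{1/8}\sigma(r_0)|q|\,\|\psi\|_{r_0,3/4}.
\end{equation}
The extra weight on the left will be used in Section \ref{sec-zero}. By \eqref{sums}, the remaining part of $J$ satisfies
\begin{equation}\label{first}
|(\chi,\one_{\cP\le2z_{w_0+2}}J)|\lesssim\beta^{1/8}\sigma(r_0)|q|\,\|\chi\|_{r_0,3/4}.
\end{equation}

\textbf{Step 3: conclusion.} Let $E_q^r=\Theta_q^r-\nu(r)$ and $\eta=C_2\beta^{1/8}$. By \eqref{nu}, $\cD_w=\nu_w\cD+\cD[\bar E^w]+O(\delta\nu_w)\cD$. Expand the inverse to first order and use Lemma \ref{lem-stab}(a):
$$(J_e^w,\cD_w^{-1}J_e^w)=|q|^2\frac{\mathsf W_w}{\nu_w}-\nu_w^{-2}\big(\cD^{-1}J_e^w,\cD[\bar E^w]\cD^{-1}J_e^w\big)+O\big((\eta^2+\delta)\delta\sigma_w|q|^2\big).$$
Moreover $\sum_{w\ge w_0+2}\mathsf W_w/\nu_w=\nu(r_0)-\kappa+O(\delta\nu(r_0))$. Together with \eqref{window}--\eqref{first}, this yields
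$$\|(E+\cT E)_q^{r_0}\|\lesssim(\beta^{1/8}+\eta^2)\,\nu(r_0).$$
The same argument applies to every $r_0\ge z_{w_0}$. Lemma \ref{lem-stab}(b) gives $\|E_q^{r_0}\|\le C(\beta^{1/8}+\eta^2)\nu(r_0)$. Choose $C_2=2C$, and then $\beta_0$ so small that $\eta^2\le\beta^{1/8}$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-visc}]
Let $f$ be a polynomial and $\psi=(\bar\lambda-L^*)^{-1}f$, with $|\lambda|\lesssim\nu(\rho_0)\rho_0^2$. Take $s'=0$. By Lemma \ref{lem-error}, $\|\bar C_{\rho_j}F_j\|\lesssim\|F_j\|_1/\rho_j\lesssim[\psi]_{5/8}/\rho_0$. So Proposition \ref{prop-apriori} gives
\begin{equation}\label{L2}
\nu(\rho_0)[\psi]_{5/8}^2\lesssim\|f\|\big(\|\psi\|+[\psi]_{5/8}/\rho_0\big).
\end{equation}
Choose $\rho=\rho_0=|k|$ and $\lambda=\nu(\rho)\rho^2$. Since $\|\psi\|\le\|f\|/\lambda$, we obtain $[\psi]_{5/8}\lesssim\|f\|/(\nu(\rho)\rho)$.

Now use \eqref{identity} with $F=e$. We have $\|\bar C_\rho e\|\lesssim2^{-\Lambda}$. By \eqref{R-bound} and Lemma \ref{lem-comm}(c), the terms with $\cR_\rho$ and $A_r^\flat$ are $O(\beta^{1/4}\|f\|)$. By \eqref{good} and \eqref{nu}, $|k|^2\Theta_k^r=\lambda(1+O(\beta^{1/8}))$. Therefore
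$$(f,e)=2\lambda(\psi,e)+O(\beta^{1/8}\|f\|).$$
As $f$ is arbitrary, $y=2\lambda(\lambda-L)^{-1}e$ satisfies $\|y-e\|\lesssim\beta^{1/8}$. Since $(L+\lambda)y=2\lambda(y-e)$ and the semigroup is a contraction, Duhamel's formula gives $\|S_t^{\kappa,M}y-{\rm e}^{-\lambda t}y\|\le2\|y-e\|$ for all $t$. Replacing $y$ by $e$ proves \eqref{relax}.
\end{proof}

Since $\cD\ge\cP$, we always have $\|\psi\|\lesssim\|\psi\|_{\rho_0,3/4}$. So \eqref{L2} also shows that, on functions of mean zero,
\begin{equation}\label{resolvent}
\|(\lambda-L)^{-1}\|\lesssim1/\sigma(\rho_0)\qquad\text{if }\Re\lambda>0,\ \ |\lambda|\le\sigma(\rho_0)\rho_0^2 .
\end{equation}

\section{Zero-noise limit}\label{sec-zero}

\subsection{Comparison of two noises}

Let $(\kappa,M)$ and $(\tilde\kappa,\tilde M)$ be admissible, with $\tilde\kappa\le\kappa$. A tilde marks objects of the second system. Define $r_*$ by $\sigma(r_*)=\kappa$. Then $M,\tilde M\ge r_*$, and \eqref{def-nu} gives $|\nu-\tilde\nu|\lesssim\kappa$. Put $\eps(r)=(\kappa/\nu(r))^\varsigma$ and
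$$Z_\Theta=\sup\frac{\|\Theta_q^r-\tilde\Theta_q^r\|}{\nu(r)\eps(r)},\qquad Z_\chi=\sup\frac{\|\cN^s(\chi_e^r-\tilde\chi_e^r)\|_{r,3/4}}{|q|\,\eps(r)} .$$
The suprema are over $r\ge1$, $|q|\le2^{-\Lambda}r$ and unit $e\in\fh_q$. They are finite by Proposition \ref{prop-good}.

\begin{lemma}\label{lem-compare}
Let $r_0\le\rho_0$ and $0\le\lambda\lesssim\sigma(\rho_0)\rho_0^2$. Let $(\lambda-L_{r_0}^*)\psi=f$ and $(\lambda-\tilde L_{r_0}^*)\tilde\psi=\tilde f$. If $s'=s$, assume $r_0=\rho_0$. Define $F_j$ from $\psi-\tilde\psi$, and suppose that the left side of \eqref{identity} with $F=F_j$ is the same for both systems whenever $2\rho_j\le r_*$. Then
$$[\psi-\tilde\psi]_{3/4}\lesssim\eps(\rho_0)\big(1+Z_\Theta+\beta^{1/4}Z_\chi\big)\big([\psi]_{5/8}+[\tilde\psi]_{5/8}\big).$$
\end{lemma}

\begin{proof}
If $2\rho_0>r_*$, then $\eps(\rho_0)\gtrsim1$ and there is nothing to prove. Otherwise let $n$ be the largest index with $2\rho_n\le r_*$. For $j\le n$ the vector $F_j$ belongs to both Fock spaces. Subtracting the two identities gives, at $\rho=\rho_j$,
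$$\lambda(\psi-\tilde\psi,F_j)+(\cQ+\cR)(\psi-\tilde\psi,F_j)=(\tilde\cQ-\cQ+\tilde\cR-\cR)(\tilde\psi,F_j).$$
Apply Lemma \ref{lem-error} to $y=\chi-\tilde\chi$, and to $y=\tilde\chi$ for the term containing $\kappa-\tilde\kappa$. Since $\kappa\lesssim\sigma(\rho_j)\eps(\rho_j)$, the right side is at most
$$C\sigma(\rho_j)\eps(\rho_j)\big(1+Z_\Theta+\beta^{1/4}Z_\chi\big)\|\cN^{s'}\tilde\psi\|_{\rho_j,7/8}\|\cN^{s'}(\psi-\tilde\psi)\|_{\rho_j,7/8}.$$
We have $\eps(\rho_j)\lesssim2^{j/8}\eps(\rho_0)$. Multiply by $2^{-j/2}$ and sum. By the Cauchy--Schwarz inequality and \eqref{blocks}, the total is at most
$$C\sigma(\rho_0)\eps(\rho_0)\big(1+Z_\Theta+\beta^{1/4}Z_\chi\big)[\tilde\psi]_{5/8}[\psi-\tilde\psi]_{3/4}.$$
Lemma \ref{lem-coer} with $\theta=3/4$ bounds the left side from below. The part above $\rho_n$ is controlled by
$$[\one_{\cP>\rho_n}(\psi-\tilde\psi)]_{3/4}\lesssim(\kappa/\sigma(\rho_0))^{1/8}[\psi-\tilde\psi]_{5/8}\lesssim\eps(\rho_0)\big([\psi]_{5/8}+[\tilde\psi]_{5/8}\big).$$
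Absorbing the small terms finishes the proof.
\end{proof}

\begin{proposition}\label{prop-compare}
We have $Z_\Theta+Z_\chi\lesssim1$. Consequently, for each polynomial $f$ and each $\lambda>0$, and for $\kappa$ small,
\begin{equation}\label{cauchy}
\|(\lambda-L)^{-1}f-(\lambda-\tilde L)^{-1}f\|\le C_{f,\lambda,\beta}\,\kappa^\varsigma .
\end{equation}
\end{proposition}

\begin{proof}
Apply Lemma \ref{lem-compare} to the correctors, with $\lambda=0$, $s'=s$ and $\rho_0=r_0$. Its hypothesis holds because $J$ and $\tilde J$ agree on $\{\cP\le r_*\}$ and are orthogonal to vectors with three or more particles. This gives $Z_\chi\lesssim1+Z_\Theta$ for small $\beta$.

Let $E=\Theta-\tilde\Theta$, and let $\cT$ refer to the first system. We claim that
\begin{equation}\label{claim}
\|(E+\cT E)_q^{r_0}\|\lesssim\nu(r_0)\eps(r_0)\big(1+\beta^{1/8}(Z_\Theta+Z_\chi)\big).
\end{equation}
If $r_0\ge{\rm e}^{-4\delta/\beta}r_*$, both $E$ and $\cT E$ are $O(\kappa)$, and the claim is clear. Otherwise we subtract the formulas of Step 2 in Proposition \ref{prop-good}. We first discard the windows with $2z_{w+1}>r_*$. By \eqref{J-bound}, they contribute $O(\kappa^{3/8}\sigma(r_0)^{5/8})$ to each viscosity. They contribute $O(\kappa)$ to $\cT E$.

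In the other windows $J_e^w$ is the same for both systems, and $\nu_w\asymp\tilde\nu_w\asymp\sigma_w$. Each term of $X_w-\tilde X_w$ contains one difference, of $\psi$, of $F^w$, of the correctors in $\cR$, or of $\kappa$. The first has relative size $Z_\chi\eps(r_0)$. The others have relative size at most
$$C(1+Z_\Theta+Z_\chi)\eps(z_w)\lesssim(1+Z_\Theta+Z_\chi)\eps(r_0)(\sigma(r_0)/\sigma_w)^{1/8}.$$
So the estimates leading to \eqref{X-sum} bound $|q|^{-2}\sum_w|X_w-\tilde X_w|$ by the right side of \eqref{claim}. The difference of the terms \eqref{first} is bounded in the same way.

Finally, $\cD_w^{-1}-\tilde\cD_w^{-1}=-\cD_w^{-1}\cD[\bar E^w]\tilde\cD_w^{-1}$. Both inverses equal $(\nu_w\cD)^{-1}$ up to a relative error $O(\beta^{1/8}+\kappa/\nu_w)$, and $\|\bar E^w\|\lesssim\nu_w\min(1,Z_\Theta\eps(z_w))$. The main terms in \eqref{window} therefore give $-\cT E$, up to
$$C\sum_w\delta\big(\beta^{1/8}Z_\Theta\nu_w\eps(z_w)+\kappa\big)\lesssim\beta^{1/8}Z_\Theta\nu(r_0)\eps(r_0)+\kappa\big(1+\log(\sigma(r_0)/\kappa)\big).$$
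This proves \eqref{claim}. Lemma \ref{lem-stab}(b) now gives $Z_\Theta\lesssim1+\beta^{1/8}(Z_\Theta+Z_\chi)$, and so $Z_\Theta+Z_\chi\lesssim1$.

For \eqref{cauchy}, apply Lemma \ref{lem-compare} with $s'=0$ and $r_0=0$. Choose $\rho_0$ larger than the frequencies of $f$, with $\lambda\le\sigma(\rho_0)\rho_0^2$. Then $f$ is orthogonal to all the corrector terms, and \eqref{L2} bounds $[\psi]_{5/8}$ and $[\tilde\psi]_{5/8}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-zero}}

\textbf{Step 1: the nonlinear term.} Let $u=u^{\kappa,M}$. For a polynomial $V$ of mean zero, put $\lambda=1/t$ and $g=(\lambda-L)^{-1}V$. Then $\int_0^tV(u_\tau)\,\d\tau$ is the sum of $\lambda\int_0^tg(u_\tau)\,\d\tau+g(u_0)-g(u_t)$ and a martingale. The martingale has second moment $2t(\Re(V,g)-\lambda\|g\|^2)$. Hence
\begin{equation}\label{KV}
\E\Big|\int_0^tV(u_\tau)\,\d\tau\Big|^2\lesssim t\Re(V,(\lambda-L^*)^{-1}V).
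\end{equation}

Let $e\in\fh_k$ be a unit vector and $\rho\ge|k|$. Let $V$ be the restriction of $Le+\kappa|k|^2e$ to any symmetric set of pairs with $\cP\ge\rho$. It satisfies \eqref{J-bound} with $k$ in place of $q$. Suppose $\lambda\le\sigma(\rho)\rho^2$, and apply Proposition \ref{prop-apriori} to $\psi=(\lambda-L^*)^{-1}V$, with $\rho_0=\rho$ and $s'=0$. Only the one-particle component of $\psi$, which has frequency $k$, contributes to $(V,\bar C_{\rho_j}F_j)$. By \eqref{good}, all terms on the right are $O(|k|\sigma(\rho)[\psi]_{5/8})$. So $[\psi]_{5/8}\lesssim|k|$, and \eqref{KV} gives
\begin{equation}\label{tail}
\E\Big|\int_0^tV(u_\tau)\,\d\tau\Big|^2\lesssim t|k|^2\sigma(\rho)\qquad\text{if }t^{-1}\le\sigma(\rho)\rho^2 .
\end{equation}
For $t\le\sqrt\beta$, choose $\rho\ge1$ with $t^{-1}=\sigma(\rho)\rho^2$ and use \eqref{tail} at $\rho\vee|k|$. The pairs with $\cP<\rho$ have squared norm $O(|k|^2\sigma(\rho)^2\rho^2)$, so they obey the same bound trivially. Therefore
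\begin{equation}\label{holder}
\E\Big|\int_0^t\<B_M(u_\tau),e\>\,\d\tau\Big|^2\le C_\beta|k|^2\,t^{2/(2-\beta)} .
\end{equation}

\textbf{Step 2: convergence.} The exponent in \eqref{holder} exceeds $1$. Kolmogorov's criterion in $H^{-3}$ shows that $\int_0^\cdot B_M(u)\,\d\tau$ is tight in $C([0,T];H^{-4})$. The integrals of the two terms on the right of \eqref{ou} tend to zero in this space as $\kappa\to0$. So the laws of $u^{\kappa,M}$ are tight.

Extend $S_t^{\kappa,M}$ to $L^2(\mu)$ by freezing the modes above $M$. By \eqref{cauchy} and density, the resolvents converge strongly as $\kappa\to0$ to a limit $R_\lambda$. By \eqref{holder} and the Gaussian moments of $u_t$, we have $S_t^{\kappa,M}f\to f$ as $t\to0$, uniformly in the admissible pair, for each polynomial $f$. Thus $\lambda R_\lambda\to1$ strongly as $\lambda\to\infty$, and $R_\lambda$ has dense range. The Trotter--Kato theorem \cite[Section III.4]{EN} now shows that $S_t^{\kappa,M}$ converges strongly to a contraction semigroup $S_t$. The finite-dimensional distributions converge to those of the stationary Markov process with this semigroup. With tightness, this proves (i).

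For (ii), test \eqref{ou} with $\phi$ and replace the nonlinear term by its version with $P_\rho u$. By \eqref{tail}, the error has second moment at most $C_\phi t\sigma(\rho)$ for large $\rho$. Let $\kappa\to0$, using Fatou's lemma, and then let $\rho\to\infty$.

\textbf{Step 3: mixing and randomness.} Since $\nu\to\nu_*$ pointwise, \eqref{relax} passes to the limit. So does \eqref{resolvent}. Hence the generator of $S_t$, on functions of mean zero, has no spectrum on the imaginary axis. A bounded semigroup with this property tends strongly to zero \cite{AB}. This proves (iii).

Let $G$ be the set of initial data for which the conditional law is a Dirac mass. By the Markov property, a path started in $G$ is almost surely in $G$ at each time, so $S_t\one_G\ge\one_G$. Equality holds because $\mu$ is invariant, and (iii) gives $\mu(G)\in\{0,1\}$. If $\mu(G)=1$, then each $S_t$ is an isometry, which contradicts (iii). This proves (iv). \qed

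\appendix

\section{Scaling limit of the transport noise}\label{app-A}

\begin{proof}[Proof of Proposition \ref{prop-N}]
The operators $T_j=\sqrt{c\kappa}\,\theta^N_{n_j}P_R\Pi(g_j\cdot\nabla\,\cdot)$ are skew-symmetric on $P_RH$. All vector fields in \eqref{galerkin} are thus divergence free and tangent to spheres, so the solution is global and stationary. For real $\phi,\phi'\in P_MH$, the process $\<u,\phi\>$ has drift $-\<B_M(u),\phi\>+\<u,\sum_jT_j^2\phi\>$. By Section \ref{sec-noise}, $\sum_jT_j^2\phi\to\kappa\Delta\phi$.

The bracket of $\<u,\phi\>$ and $\<u,\phi'\>$ has density $2Q(u)$, where $Q(u)=\sum_j\<u,T_j\phi\>\<u,T_j\phi'\>$. The mean of $Q$ is $-\<\phi,\sum_jT_j^2\phi'\>$, which tends to $\kappa\<\nabla\phi,\nabla\phi'\>$. The matrix of $Q$ is $D_\phi D_{\phi'}^*$, where $D_\phi$ maps $(x_j)\in\ell^2$ to $\sum_jx_jT_j\phi$. Since the $g_j$ are orthonormal,
$$\|D_\phi\|\le C_{\kappa,\phi}\|\theta^N\|_{\ell^\infty}\to0,\qquad\|D_{\phi'}\|_{HS}\le C_{\kappa,\phi'} .$$
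So the variance of $Q$ tends to zero. By stationarity, the drift and the bracket density have moments of all orders bounded in $N$. Hence $P_Mu$ is tight, and every limit point solves the martingale problem for \eqref{ou}. That equation has additive noise and locally Lipschitz drift, so its solution is unique.
\end{proof}

\section{Stability of the recursion for the viscosity}\label{app-B}

\begin{proof}[Proof of Lemma \ref{lem-stab}]
\textbf{Step 1: lattice sums.} Let $\zeta=(\hat q,e)$, where $\hat q=q/|q|$ and $e$ is a complex unit vector with $e\cdot q=0$. For $n$ on the unit sphere put
$$T_\zeta(n)=(2c_d)^{-1/2}\big(\Pi_n\hat q\otimes\Pi_ne+\Pi_ne\otimes\Pi_n\hat q\big).$$
The spherical mean of $|T_\zeta|^2$ is $1$. Indeed, we may treat the real and imaginary parts of $e$ separately, and the mean of $(1-n_1^2)(1-n_2^2)+n_1^2n_2^2$ is $1-\frac2d+\frac2{d(d+2)}=c_d$.

In $J_e^w$ we have $|q|\ll z_w$. Replacing $m=q-l$ by $-l$ in \eqref{vertex} and in $\cD$ makes a relative error $O(|q|/|l|)$, and moves the boundary of the window by $O(|q|)$. Each change costs $O(\beta\sigma_w^2|q|^2)$. Put $\pi_l=c_dK(l)^2/(2|l|^2)$, and let $\sum^w$ run over $z_w<|l|\le z_{w+1}\wedge M$. For matrices with $\|E_l\|\le1$, the symmetry between $l$ and $m$ gives
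\begin{equation}\label{B1}
|q|^{-2}\big(\cD^{-1}J_e^w,\cD[E]\cD^{-1}J_e^w\big)={\sum}^w\pi_l\,\big(T_\zeta(\hat l),(E_l\otimes1)T_\zeta(\hat l)\big)+O(\beta\sigma_w^2).
\end{equation}
If $h$ is a function on the sphere with Lipschitz norm $O(1)$ and mean $\bar h$, comparison with the integral \eqref{def-nu} gives
\begin{equation}\label{B2}
{\sum}^w\pi_l\,h(\hat l)=\mathsf W_w\bar h+O(\beta\sigma_w^2).
\end{equation}
Taking $E=1$ proves (a).

\textbf{Step 2: mixing of directions.} We claim that there is $\varrho>0$ such that, for all $\zeta,\zeta'$,
\begin{equation}\label{B3}
\text{the spherical mean of }\ \big\|T_\zeta T_\zeta^*-T_{\zeta'}T_{\zeta'}^*\big\|_{\rm tr}\ \text{ is at most }2(1-\varrho).
\end{equation}
The trace norm is at most $|T_\zeta|^2+|T_{\zeta'}|^2$, with strict inequality where $(T_\zeta,T_{\zeta'})\ne0$. By compactness, it suffices to show that this product does not vanish identically. Write $S=\hat q\otimes\bar e+\bar e\otimes\hat q$ and $S'=\hat q'\otimes e'+e'\otimes\hat q'$. Then
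$$2c_d\,(T_\zeta,T_{\zeta'})=\operatorname{tr}(SS')-2\,n\cdot SS'n+(n\cdot Sn)(n\cdot S'n).$$
If this vanished on the sphere, the polynomial $|n|^2$ would divide $(n\cdot Sn)(n\cdot S'n)$, a product of four nonzero linear forms. For $d=3$ this is impossible because $|n|^2$ is irreducible over $\mathbb C$. For $d=2$ it is impossible because the four forms are multiples of real ones. This proves \eqref{B3}. Fix $\varsigma\in(0,1/8]$ with $\varsigma<\varrho$.

\textbf{Step 3: proof of (b).} Put $h(r)=\nu(r)^{1-\varsigma'}$, $h_w=h(z_w)$ and $p_w=\mathsf W_w/\nu_w^2\lesssim\delta$. Since $\mathsf W_w=\int_{\nu_{w+1}}^{\nu_w}x\,\d x$,
\begin{equation}\label{B4}
\sum_{w'\ge w}p_{w'}h_{w'}\le\frac{h_w}{1-\varsigma},\qquad\sum_{w'\ge w}\frac{\beta\sigma_{w'}^2}{\nu_{w'}^2}\,h_{w'}\lesssim\delta h_w .
\end{equation}
Let $Z=\sup\|E_q^r\|/h(r)$, which is finite. For each $r$, let $x(r)$ be the midpoint of the smallest interval containing the eigenvalues of all the $E_q^r$. Let $D=\sup\|E_q^r-x(r)\|/h(r)$ and $x_w=\Av_{z_{w+1}}x(r)$. Then $\|\bar E^w_l-x_w\|\le Dh_w$.

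Insert $\bar E^w=x_w+(\bar E^w-x_w)$ in \eqref{B1}. By \eqref{B2}, the scalar part does not depend on $\zeta$, up to the lattice error. By \eqref{B2}--\eqref{B4}, the values of $(e,(\cT E)_q^re)$ for two choices of $(q,e)$ differ by at most
$$\Big(2D\,\frac{1-\varrho}{1-\varsigma}+C\delta Z\Big)h(r).$$
The hypothesis gives $2D\le2D\frac{1-\varrho}{1-\varsigma}+C\delta Z+2$, and hence $D\lesssim1+\delta Z$.

Let $\Sigma_w=\sum_{w'\ge w}p_{w'}x_{w'}$. Consecutive $\Sigma_w$ differ by $O(\delta Zh_w)$. So the hypothesis and the bound on $D$ give
\begin{equation}\label{B5}
x(r)=-\Sigma_{w(r)+2}+O\big((1+\delta Z)h(r)\big),\qquad x_w=-\Sigma_{w+1}+O\big((1+\delta Z)h_w\big).
\end{equation}
It follows that
$$\Sigma_w=(1-p_w)\Sigma_{w+1}+O\big((1+\delta Z)p_wh_w\big).$$
Since $0\le p_w\le1$ and $\Sigma_w=0$ for large $w$, \eqref{B4} yields $|\Sigma_w|\lesssim(1+\delta Z)h_w$. By \eqref{B5}, $Z\lesssim1+\delta Z$. For small $\beta$ this gives $Z\lesssim1$.
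\end{proof}

\end{document}
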